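\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{step}{Step}

\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathsf{D}}

\begin{document}
\title[Uniformization of length surfaces with arbitrary measure]{Sobolev coordinates and uniformization of length surfaces with arbitrary measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a length space homeomorphic to $\R^2$ or to a closed surface, let $\mu$ be any Radon measure on $X$, and let $1<p<\infty$. We construct a locally Lipschitz homeomorphism from $X$ onto a smooth surface such that the functions which are smooth in these coordinates are locally dense in the Sobolev space $N^{1,p}(X,\mu)$. The homeomorphism carries the $p$-modulus of every curve family exactly to the modulus given by a measurable Finsler structure. Nothing is assumed about area, dimension, doubling or reciprocality, so $X$ may be fractal. As applications, we give an infinitesimal characterization of the reciprocal lower bound of Rajala and Romney, a global homeomorphic chart for surfaces with a Poincar\'e inequality, and coordinates with a smooth core for diffusions on planar fractals such as the Sierpi\'nski carpet.
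\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Koebe and Poincar\'e, a simply connected Riemannian surface has global coordinates in which its conformal geometry is the standard one. The uniformization problem for metric spaces asks what remains of this when the surface has only a distance function. The theorem of Bonk and Kleiner \cite{BK} on Ahlfors $2$-regular spheres is a basic result in this direction, and \cite{Nta} surveys the subject.

In a metric space, conformal geometry is described by modulus. Let $(X,d)$ carry a Radon measure $\mu$, and let $1<p<\infty$. All our curves are non-constant and defined on compact intervals. For a curve family $\Gamma$, set
$$\Mod_p\Gamma=\inf\int_X\rho^p\,d\mu,$$
where $\rho$ ranges over the Borel functions $X\to[0,\infty]$ with $\int_\gamma\rho\,ds\geq1$ for every rectifiable $\gamma\in\Gamma$. We write $N^{1,p}(X)$ for the Newtonian Sobolev space and $g_u$ for the minimal $p$-weak upper gradient of $u$; see \cite{HKST}. A {\it quadrilateral} $Q$ in a surface is a closed disk whose boundary is divided into four arcs. The two families of curves in $Q$ joining opposite arcs are denoted by $\Gamma_1(Q)$ and $\Gamma_2(Q)$.

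Suppose first that $X$ is homeomorphic to $\R^2$ and that $\mu=\mathcal H^2$ is locally finite. Rajala \cite{Raj} showed that $X$ is quasiconformally equivalent to a planar domain precisely when it satisfies three modulus conditions, known together as reciprocality. One of them is the lower bound
\begin{equation}\label{equ:lower}
\Mod_2\Gamma_1(Q)\cdot\Mod_2\Gamma_2(Q)\geq1/\kappa\quad\text{for all quadrilaterals }Q.
\end{equation}
In search of minimal hypotheses, Rajala and Romney \cite{RR} proved that \eqref{equ:lower} is automatic. The best constant, $\kappa=(4/\pi)^2$, is due to Eriksson-Bique and Poggi-Corradini \cite{EP1}. Meier--Wenger \cite{MW} and Ntalampekos--Romney \cite{NR1,NR2} then found a weakly quasiconformal parametrization for every surface of locally finite area.

This theory has two limitations. Without reciprocality, the parametrization may collapse continua to points, and it controls modulus in one direction only. Moreover, finite area is needed throughout; the results for fractal surfaces in \cite{RRR} also pass through a metric of locally finite area. We show that for length spaces both limitations disappear if the model surface is given a measurable Finsler structure.

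\begin{defi}
A {\it measurable Finsler structure} on a smooth surface $M$ is a locally bounded Borel function $H\colon T^*M\to[0,\infty)$ that is a seminorm on each cotangent space. The length of a tangent vector $v$ is
$$H^*(v)=\sup\{\xi(v):H(\xi)\leq1\}\in[0,\infty].$$
On a rectifiable curve $\gamma$ in $M$, with a Lipschitz parametrization, put $ds_H=H^*(\gamma')\,dt$. For a Radon measure $\lambda$ on $M$, define $\Mod_p(\Gamma;H,\lambda)$ as above, using $\lambda$, $ds_H$, and the rectifiable curves with $\int_\gamma ds_H<\infty$.
\end{defi}

\begin{thm}\label{thm:main}
Let $M$ be $\R^2$ or a smooth closed connected surface. Let $X$ be a length space homeomorphic to $M$, let $\mu$ be a Radon measure on $X$, and let $1<p<\infty$. There are a locally Lipschitz homeomorphism $\varphi\colon X\to M$ and a measurable Finsler structure $H$ on $M$ with the following properties.
\begin{enumerate}
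\item[(i)] For every $\psi\in C_c^\infty(M)$ we have $g_{\psi\circ\varphi}=H(d\psi)\circ\varphi$ almost everywhere.
\item[(ii)] Every compactly supported $u\in N^{1,p}(X)$ is the limit in $N^{1,p}(X)$ of functions $\psi_k\circ\varphi$ with $\psi_k\in C_c^\infty(M)$. If $u$ is Lipschitz, the convergence can also be made uniform.
\item[(iii)] For every curve family $\Gamma$ in $X$,
$$\Mod_p\Gamma=\Mod_p(\varphi(\Gamma);H,\varphi_\#\mu).$$
Moreover, $\ell(\gamma)=\int_{\varphi\circ\gamma}ds_H$ for $p$-almost every curve $\gamma$.
\end{enumerate}
\end{thm}

The Hausdorff dimension of $X$ may be infinite, and $\mu$ need not be related to the metric or have full support. To our knowledge the theorem is new even when $\mu=\mathcal H^2$ is finite. In that case the existence of non-reciprocal surfaces shows that $H$ cannot in general be replaced by the standard conformal structure. The map $\varphi$ depends on $\mu$ and $p$. Our proof uses the length metric in an essential way, and we do not know whether a version with $\varphi\in N^{1,p}_{\rm loc}$ holds for all metrics on a surface.

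The closest earlier results for general measures concern measurable charts. Cheeger \cite{Che} constructed them on {\it PI spaces}, that is, complete spaces with a doubling measure and a Poincar\'e inequality. Eriksson-Bique and Soultanis \cite{ES} constructed weak charts on all complete separable spaces of finite Hausdorff dimension. For surfaces of finite area, see also \cite{LS,MR}. These charts live on countably many Borel sets and need not be injective. Theorem \ref{thm:main} replaces them by one homeomorphism, compatible with both the topology and the Sobolev space.

Our first application determines which measures satisfy \eqref{equ:lower}, and with which constant. Fix a smooth Riemannian metric on $M$ with area measure $A$. Let $\theta$ be the density of the absolutely continuous part of $\varphi_\#\mu$ with respect to $A$.

\begin{thm}\label{thm:lower}
In the setting of Theorem \ref{thm:main} with $p=2$, inequality \eqref{equ:lower} holds with the constant $\kappa>0$ if and only if, for $A$-almost every $z\in M$,
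\begin{equation}\label{equ:pointwise}
|\xi\wedge\eta|\leq\sqrt\kappa\,\theta(z)H(\xi)H(\eta)\quad\text{for all }\xi,\eta\in T_z^*M.
\end{equation}
\end{thm}

The second application is a global form of Cheeger's theorem on surfaces.

\begin{cor}\label{cor:PI}
Let $X$ be a PI space homeomorphic to $M$. There is a locally Lipschitz homeomorphism $\varphi\colon X\to M$ with the following property. For every Lipschitz function $u$ and almost every $x$ there is a covector $a$ such that, in local coordinates on $M$,
$$u(y)-u(x)=a\cdot(\varphi(y)-\varphi(x))+o(d(x,y))\quad\text{as }y\to x.$$
\end{cor}

In particular the analytic dimension is at most two, although the point here is that one homeomorphism serves everywhere. See \cite{KS,EM} on the analytic dimension of PI manifolds.

Finally, in Feller's theory a diffusion on an interval is put in a standard form by a homeomorphism, its scale function. On the Sierpi\'nski gasket, Kigami's harmonic coordinates \cite{Kig} play a similar role. Our method gives such coordinates for a large class of planar diffusions, with no self-similarity. We use the terminology of \cite{FOT} and write $\mu_{\langle u,v\rangle}$ for energy measures, normalized to have total mass $\mathcal E(u,v)$.

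\begin{thm}\label{thm:dirichlet}
Let $(\mathcal E,\mathcal F)$ be a strongly local regular Dirichlet form on a continuum $K\subset\R^2$. Assume that $\mathcal F\subset C(K)$ and that $\{u:\mathcal E(u,u)\leq1\}$ is equicontinuous. Then there is a homeomorphism $\varphi=(\varphi_1,\varphi_2)$ of $\R^2$ such that the functions $\psi\circ\varphi|_K$, $\psi\in C^\infty(\R^2)$, form a core, and
$$\mathcal E(\psi\circ\varphi,\psi\circ\varphi)=\sum_{i,j=1}^2\int_K(\partial_i\psi\,\partial_j\psi)\circ\varphi\,d\mu_{\langle\varphi_i,\varphi_j\rangle}.$$
\end{thm}

This applies to the Dirichlet form of Brownian motion on the standard Sierpi\'nski carpet \cite{BB,KZ}.

The homeomorphism is a limit of Lipschitz maps with connected fibers. Given such a map $\varphi$ and a Lipschitz function $u$, we perturb both so that $u$ becomes a Lipschitz function of $\varphi$. We first do this on a fine graph in $X$. In each face we then replace $(\varphi,u)$ by a saddle surface in $\R^3$, which does not increase the gradient. A theorem of Petrunin and Stadler \cite{PS} implies that this surface is a Lipschitz graph. Replacement cell by cell, with strong convergence deduced from convergence of energy, is an idea from the approximation theory of Sobolev homeomorphisms \cite{IKO,IO}. There the replacement is harmonic. Here no elliptic theory is available, and saddle maps take its place.

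Section \ref{sec:preliminaries} fixes notation and states the abstract result, Theorem \ref{thm:core}, from which the others follow. Section \ref{sec:saddle} treats saddle maps, and Section \ref{sec:coordinates} proves Theorem \ref{thm:core}. We deduce Theorem \ref{thm:main} in Section \ref{sec:sobolev} and the applications in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:preliminaries}

Unless stated otherwise, $M$ is from now on a closed surface and $X$ is a geodesic space homeomorphic to $M$. The plane is reduced to this case at the end of Section \ref{sec:sobolev}.

We write $\Lip f$ for the Lipschitz constant of $f$, and $\Lip(X)$ for the space of real Lipschitz functions. By McShane's theorem, a Lipschitz function on a subset extends to $X$ with the same Lipschitz constant and the same bounds. Since $X$ is geodesic, a map on $X$ is $L$-Lipschitz if it is so locally, or on each member of a finite closed cover.

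A {\it broken geodesic} is a finite concatenation of geodesic segments. Any two points of a connected open set are joined by a broken geodesic inside it. From a finite concatenation of arcs with distinct endpoints one obtains an arc by {\it erasing loops}: follow the first arc until it meets a later one, switch to the last arc through that point, and repeat. The result consists of subarcs of the given arcs, in the original order and direction.

A continuous surjection of compact metric spaces is {\it monotone} if its fibers are connected. Preimages of connected sets are then connected. A monotone map between homeomorphic closed surfaces is a uniform limit of homeomorphisms, and the preimage of an open disk under it is an open disk; see \cite{You} and \cite[Sec. 6]{NR2}.

The following is a variant of Weaver's notion of a derivation \cite{Wea}.

\begin{defi}
Let $\nu$ be a finite measure on a standard Borel space $\Omega$, let $b\colon\Omega\to X$ be a Borel map, and let $\mathsf H$ be a separable Hilbert space. A {\it derivation} is a linear map $\D\colon\Lip(X)\to L^\infty(\nu;\mathsf H)$ such that
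\begin{enumerate}
\item[(D1)] $|\D u|\leq\Lip u$;
\item[(D2)] $\D(uv)=(u\circ b)\D v+(v\circ b)\D u$;
\item[(D3)] if $u_k\to u$ uniformly and $\sup_k\Lip u_k<\infty$, then $\D u_k\to\D u$ weakly in $L^2(\nu;\mathsf H)$.
\end{enumerate}
\end{defi}

Fix a derivation and an exponent $2\leq q<\infty$. For a Lipschitz map $f\colon X\to\R^n$ put $|\D f|^2=\sum_i|\D f_i|^2$ and
$$\|f\|=\sup_X|f|+\|\D f\|_{L^q(\nu)}.$$

\begin{lemm}\label{lemm:calculus}
Let $f,f'\colon X\to\R^n$ be Lipschitz.
\begin{enumerate}
\item[(a)] If $\Phi\in C^1(\R^n)$, then $\D(\Phi\circ f)=\sum_i(\partial_i\Phi\circ f\circ b)\D f_i$. If $\Phi\colon\R^n\to\R^l$ is Lipschitz, then $|\D(\Phi\circ f)|\leq\Lip\Phi\cdot|\D f|$.
\item[(b)] $\D f=\D f'$ almost everywhere on $b^{-1}(\{f=f'\})$.
\item[(c)] Let $f_k\to f$ uniformly with bounded Lipschitz constants. Then convex combinations of the tails of $(f_k)$ converge to $f$ in $\|\cdot\|$. If in addition $\limsup\|\D f_k\|_{L^2}\leq\|\D f\|_{L^2}$, then $\|f_k-f\|\to0$.
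\end{enumerate}
\end{lemm}
\begin{proof}
The chain rule holds for polynomials by (D2), and then for $C^1$ functions by (D1). The inequality in (a) follows by mollification and (D3), since pointwise bounds survive weak limits.

For (b), let $u$ be a component of $f-f'$. The functions $k^{-1}\arctan(ku)$ tend to zero uniformly. Their images under $\D$ converge boundedly to $\chi_{\{u\circ b=0\}}\D u$, which therefore vanishes by (D3).

For $q=2$, part (c) follows from (D3), Mazur's lemma, and the fact that weak convergence together with convergence of norms gives strong convergence. The other exponents follow because the $\D f_k$ are uniformly bounded.
\end{proof}

\begin{thm}\label{thm:core}
There is a Lipschitz homeomorphism $\varphi\colon X\to M$ such that $\{\psi\circ\varphi:\psi\in C^\infty(M)\}$ is dense in $(\Lip(X),\|\cdot\|)$.
\end{thm}

\section{Saddle maps}\label{sec:saddle}

Let $\Delta$ be a closed topological disk and $f\colon\Delta\to\R^n$ a continuous map. A {\it hat} of $f$ is a component of the preimage of an open half-space that does not meet $\partial\Delta$. The map is {\it saddle} if it has no hats. A saddle map sends each open set $U\subset\Int\Delta$ into the convex hull of $f(\partial U)$. Its composition with a linear map is again saddle. We use the following case of the monotonicity theorem of Petrunin and Stadler.

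\begin{thm}[\cite{PS}, Thm. 1.2]\label{thm:PS}
Let $T\subset\R^2$ be a compact strictly convex set with non-empty interior. If $f\colon\Delta\to\R^2$ is saddle and maps $\partial\Delta$ monotonically onto $\partial T$, then $f$ is a monotone map onto $T$.
\end{thm}

Saddle maps are obtained by the classical device of cutting off hats.

\begin{lemm}\label{lemm:replacement}
Let $\Delta\subset X$ be a closed disk and let $f\colon X\to\R^n$ be Lipschitz. There is a map $f'\colon X\to\R^n$ that is saddle on $\Delta$ and satisfies
\begin{equation}\label{equ:class}
f'=f\text{ on }X\setminus\Int\Delta,\qquad\Lip f'\leq\Lip f,\qquad|\D f'|\leq|\D f|.
\end{equation}
\end{lemm}
\begin{proof}
By the Arzel\`a--Ascoli theorem and (D3), the maps satisfying \eqref{equ:class} form a compact set in the uniform topology. Join each pair of points of a countable dense subset of $X$ by a geodesic, and list these geodesics as $\gamma_1,\gamma_2,\dots$. Let $f'$ minimize the lower semicontinuous functional $\sum_j2^{-j}\ell(f'\circ\gamma_j)$ subject to \eqref{equ:class}.

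Suppose that $U$ is a hat of $f'|_\Delta$. Then $U$ is open in $X$, and $f'(\partial U)$ lies in the hyperplane bounding the half-space. On $\overline U$, compose $f'$ with the orthogonal projection to this hyperplane. The new map satisfies \eqref{equ:class}, by Lemma \ref{lemm:calculus}(a),(b). No image of a $\gamma_j$ becomes longer. If $\gamma_j$ runs from $U$ to $X\setminus\Delta$, then the normal component of $(f'\circ\gamma_j)'$ is non-zero on a subset of $\gamma_j^{-1}(U)$ of positive measure. Its image thus becomes strictly shorter, which contradicts minimality.
\end{proof}

A {\it rounded polygon} is a compact convex set in $\R^2$ bounded by finitely many smooth closed arcs of positive curvature, meeting at interior angles less than $\pi$. The next lemma is a version, for merely continuous maps, of Rad\'o's gradient estimate for saddle surfaces \cite{Rad}.

\begin{lemm}\label{lemm:graph}
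Let $T$ be a rounded polygon and $\psi\in C^\infty(\R^2)$. Let $(P,v)\colon\Delta\to\R^2\times\R$ be saddle. Assume that $P$ maps $\partial\Delta$ monotonically onto $\partial T$ and that $v=\psi\circ P$ on $\partial\Delta$. Then $P$ is a monotone map onto $T$, and $v=\Psi\circ P$ for a Lipschitz function $\Psi$ on $T$.
\end{lemm}
\begin{proof}
There is $c>0$ such that, for $\xi\in\R^2$ with $|\xi|<c$, the map $z\mapsto z-\psi(z)\xi$ takes $\partial T$ homeomorphically onto the boundary of a rounded polygon $T_\xi$. Indeed, near $T$ this map is $C^2$-close to the identity. By Theorem \ref{thm:PS}, $P-v\xi$ is a monotone map onto $T_\xi$.

Write $f=(P,v)$ and $S=f(\Delta)$. Call a line or a segment {\it steep} if it is parallel to $(\xi,1)$ with $|\xi|<c$. We have shown that
\begin{equation}\label{equ:steep}
\text{the preimage under $f$ of every steep line is a continuum or empty.}
\end{equation}
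In particular, a steep segment with endpoints in $S$ lies in $S$. We claim that $S$ contains no steep segment. This gives $|v(x)-v(y)|\leq c^{-1}|P(x)-P(y)|$ for all $x,y\in\Delta$ and proves the lemma.

Suppose that $S$ contains a steep segment. After a shear we may assume that it is vertical. All nearly vertical lines are then steep, and the vertical projection of $S$ is a convex set with non-empty interior. Let $[a,a']$ be the full intersection of $S$ with the line containing the segment, and let $z$ be its projection. Choose linearly independent vectors $e_1,e_2$ such that $z+te_i$ lies in the projection of $S$ for small $t>0$.

For small $t$, a point of $S$ above $z+te_1$ is close to $[a,a']$, by compactness. It is therefore joined to $a$ or to $a'$ by a steep segment. In the second case, the points of that segment near $a'$ are joined to $a$ by steep segments. Thus $S$ contains a segment starting at $a$ whose projection has direction $e_1$. Likewise it contains a segment starting at $a'$ whose projection has direction $e_2$. These two segments are skew. If we shorten them enough, every segment from one to the other is steep. Hence $S$ contains a solid tetrahedron, and so a ball $B$.

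Take five vertical lines $L_1,\dots,L_5$ very close to the center of $B$, no three of them coplanar. For $i<j$ take a steep line $L_{ij}$ meeting $L_i$ and $L_j$ inside $B$. It misses the other three vertical lines, and for a generic choice the ten lines $L_{ij}$ are pairwise disjoint. By \eqref{equ:steep}, the preimages of these fifteen lines are continua in $\Delta$ with the same pattern of intersections. Regard $\Delta$ as a subset of the plane and thicken the continua slightly to connected open sets. We obtain a planar graph with a $K_5$ minor, which is impossible.
\end{proof}

\section{Construction of the coordinates}\label{sec:coordinates}

It is convenient to replace $M$ by a surface made of squares. Triangulate $M$ smoothly, label the vertices $1,\dots,N$, and put
$$\Sigma=\{z\in[0,1]^N:\ \max_iz_i=1\text{ and }\{i:z_i>0\}\text{ spans a simplex}\}.$$
This is a subcomplex of the unit cube, with three squares for each triangle. Radial projection to the standard simplex shows that $\Sigma$ is bi-Lipschitz homeomorphic to $M$.

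Given a finite set $C\subset[0,1]$ containing $0$ and $1$, the hyperplanes $\{z_i=c\}$, $c\in C$, cut $\Sigma$ into rectangles. We call this cell structure a {\it grid}. Suppose that a graph cuts $X$ into closed disks in the same combinatorial pattern. If a continuous map $X\to\Sigma$ sends every vertex, edge and disk monotonically onto the corresponding cell of the grid, then it is monotone. Indeed, the fiber over a point of the $1$-skeleton meets the graph in a connected set, and its connected pieces in the adjacent disks all meet that set.

\begin{lemm}\label{lemm:start}
There is a monotone Lipschitz map $X\to\Sigma$.
\end{lemm}
\begin{proof}
By the Schoenflies theorem, any two families of $k$ disjoint arcs in a connected surface are related by a homeomorphism of the surface. So there is a homeomorphism $h\colon X\to\Sigma$ such that the preimage of each edge contains a geodesic segment. Define a map $s$ on the preimage of the $1$-skeleton as follows. It agrees with $h$ at the vertices, maps the middle third of each chosen segment affinely onto the corresponding edge, and is locally constant elsewhere. This map is locally Lipschitz on a compact set, hence Lipschitz.

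For each square $T$ let $\Delta=h^{-1}(T)$, and let $\Theta$ be a bi-Lipschitz map of $T$ onto a round disk. Extend $\Theta\circ s|_{\partial\Delta}$ to a Lipschitz map $X\to\R^2$ and apply Lemma \ref{lemm:replacement}. By Theorem \ref{thm:PS}, the result maps $\Delta$ monotonically onto the round disk. Compose with $\Theta^{-1}$ and glue the pieces.
\end{proof}

The level sets of a monotone Lipschitz map need not contain rectifiable arcs. The next lemma produces arcs along which a small perturbation of a given function is increasing. The penalization in its proof is that of Ekeland's variational principle \cite{Eke}.

\begin{lemm}\label{lemm:crossing}
Let $f\colon X\to\R$ be $L$-Lipschitz, and let $r,\delta>0$. Suppose that $f(x_0)=t$ and that $x_0$ lies in the closure of $\{f>t\}$. For all sufficiently small $h>0$ there are a geodesic segment $\alpha\subset B(x_0,r)$ from $\{f=t\}$ to $\{f=t+h\}$ and a $(1+\delta)L$-Lipschitz function $\tilde f$ such that:
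\begin{enumerate}
\item[(a)] $\tilde f=f$ outside $B(x_0,r)\cap\{t<f<t+h\}$, and $t\leq\tilde f\leq t+h$ on this set;
\item[(b)] along $\alpha$, the function $\tilde f$ increases affinely from $t$ to $t+h$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $E=\{f\leq t\}$ and $F=\{f\geq t+h\}$. Let $y_0$ be a point of $F$ nearest to $x_0$; then $d(x_0,y_0)\to0$ as $h\to0$. Define $\varepsilon$ by $(1+\varepsilon)/(1-\varepsilon)=1+\delta$, and let $(x,y)\in E\times F$ minimize
$$d(x,y)+\varepsilon d(x,x_0)+\varepsilon d(y,y_0).$$
Let $\alpha\colon[0,l]\to X$ be a unit speed geodesic from $x$ to $y$. Then $h/L\leq l\leq d(x_0,y_0)$ and $d(x,x_0)\leq d(x_0,y_0)/\varepsilon$. For small $h$ we thus have $\alpha\subset B(x_0,r/2)$ and $h\leq Lr/2$.

For $x'\in E$ and $z=\alpha(s)$, minimality gives
$$l\leq d(x',y)+\varepsilon d(x,x')\leq d(x',z)+l-s+\varepsilon(s+d(x',z)).$$
Hence $s\leq(1+\delta)\dist(z,E)$, and by symmetry $l-s\leq(1+\delta)\dist(z,F)$. In particular the interior of $\alpha$ misses $E\cup F$, so $f(x)=t$ and $f(y)=t+h$.

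On $E\cup F\cup(X\setminus B(x_0,r))$ let $v$ be the truncation of $f$ to $[t,t+h]$, and put $v(\alpha(s))=t+hs/l$. Since $h/l\leq L$ and $h\leq Lr/2$, the two distance estimates show that $v$ is $(1+\delta)L$-Lipschitz. Extend it to $X$ with the same constant and with values in $[t,t+h]$. Set $\tilde f=v$ on $\{t\leq f\leq t+h\}$ and $\tilde f=f$ elsewhere.
\end{proof}

The following proposition is the main step of the paper.

\begin{prop}\label{prop:step}
Let $\varphi\colon X\to\Sigma$ be monotone and Lipschitz, let $u\in\Lip(X)$, and let $\varepsilon>0$. There are a monotone Lipschitz map $\varphi'\colon X\to\Sigma$ and $\psi\in C^\infty(\R^N)$ such that
$$\|\varphi'-\varphi\|<\varepsilon,\qquad\|u-\psi\circ\varphi'\|<\varepsilon,\qquad\Lip\varphi'\leq\Lip\varphi+\varepsilon.$$
\end{prop}
\begin{proof}
Let $L=\Lip\varphi$; we may assume that $u$ is not constant. For each $\delta\in(0,1)$ we construct a monotone Lipschitz map $\varphi^\delta\colon X\to\Sigma$ and a Lipschitz function $\Psi^\delta$ on $\Sigma$ such that, as $\delta\to0$,
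\begin{equation}\label{equ:goal}
\|(\varphi^\delta,\Psi^\delta\circ\varphi^\delta)-(\varphi,u)\|\to0,\qquad\limsup\Lip\varphi^\delta\leq L+3\Lip u.
\end{equation}
This suffices. Indeed, we may apply it to a small multiple of $u$. We may then replace $\Psi^\delta$ by a smooth function, using extension, mollification and Lemma \ref{lemm:calculus}(c).

\begin{step}[A grid and a first perturbation]
Let $Z\subset X$ be a finite $\delta$-dense set. Choose a grid such that consecutive points of $C$ are less than $\delta$ apart and every point of $\varphi(Z)$ is a vertex. For each face $T$ choose an open disk $V_T\subset\Sigma$ containing $T$, whose closure contains no midpoint of an edge outside $\partial T$. Distances in $\Sigma$ in Steps 1 and 2 refer to the maximum norm.

Let $w>0$ be less than $\delta/10$ times the smallest gap in $C$. We also require that each $V_T$ contain the $w$-neighborhood of $T$ and have distance greater than $w$ from those midpoints. For a vertex $v$ put
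$$U_v=\{|\varphi-v|_\infty<w\},\qquad U_v'=\{|\varphi-v|_\infty<w/2\}.$$
On an edge $e$, one coordinate $z_i$ runs between consecutive points $c<c'$ of $C$, and the others have constant values $e_j\in C$. Put
$$U_e=\{c+w/2<\varphi_i<c'-w/2\}\cap\{|\varphi_j-e_j|<w/2\text{ for all }j\neq i\}.$$
The open sets $U_e$ and $U_v'$ are pairwise disjoint. Since $\varphi$ is monotone, $U_v'$ is connected, and so is $U_e\cap\{\varphi_i\in J\}$ for every interval $J$.

Let $m=b_\#\nu$. For each edge $e$ choose a translate $e^*$ in an adjacent face, at distance less than $w/2$ from $e$, with $m(\varphi^{-1}(e^*))=0$. All but countably many such translates have this property. Let $O_e$ be the $r$-neighborhood of the continuum $\varphi^{-1}(e^*)$. We take $r$ so small that $O=\bigcup_eO_e$ has $m(O)<\delta$, and that $|\varphi_j-e_j|<w/2$ on $\overline{O_e}$ for $j\neq i$.

Fix consecutive $c<c'$ in $C$ and $t\in(c+w,c'-w)$. Let $e$ be an edge whose variable coordinate $z_i$ runs over $[c,c']$. By connectedness, $\varphi^{-1}(e^*)$ contains a point of $\{\varphi_i=t\}$ that lies in the closure of $\{\varphi_i>t\}$. So for all small $h$, Lemma \ref{lemm:crossing} applies to the interval $[t,t+h]$ for all these edges at once. By Vitali's covering theorem, finitely many disjoint intervals of this kind, contained in $(c+w,c'-w)$, have total length greater than $(c'-c)/(1+\delta)$. Select such intervals for every pair $c<c'$. There is then a non-decreasing, piecewise affine, $(1+\delta)$-Lipschitz function $\sigma\colon[0,1]\to[0,1]$ that fixes $C$ and is locally constant outside a compact subset of the interiors of the selected intervals.

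For each edge $e$ and each selected interval $I$ in the range of its variable coordinate $z_i$, modify $\varphi_i$ as in Lemma \ref{lemm:crossing}. The modification takes place in $\overline{O_e}\cap\{\varphi_i\in I\}$, which is a compact subset of $U_e$. These compact sets are pairwise disjoint. Call the modified map $\tilde\varphi$, and define
$$\varphi^1=(\sigma\circ\tilde\varphi_1,\dots,\sigma\circ\tilde\varphi_N).$$
Then $\varphi^1=v$ on $U_v$ and $\varphi^1(U_e)\subset e$. In particular, only one coordinate of $\varphi^1$ varies on $U_e$. Outside the compact sets above we have $\tilde\varphi=\varphi$. It follows that
\begin{equation}\label{equ:phi1}
|\varphi^1-\varphi|_\infty\leq\delta,\quad\Lip\varphi^1\leq(1+\delta)^2L,\quad|\D\varphi^1|\leq(1+\delta)|\D\varphi|\text{ off }b^{-1}(O).
\end{equation}
\end{step}

\begin{step}[A graph in $X$]
We construct an embedded copy $G\subset X$ of the $1$-skeleton of the grid. If $\gamma_e$ denotes the arc corresponding to the edge $e=[v,v']$, it will satisfy
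\begin{equation}\label{equ:graph}
Z\subset G,\qquad\gamma_e\subset U_v\cup U_e\cup U_{v'},\qquad\varphi^1\colon\gamma_e\to e\text{ is monotone}.
\end{equation}

Choose a homeomorphism $X\to\Sigma$ at distance less than $w/4$ from $\varphi$. Use it to pull back the two end pieces of length $3w/4$ of every edge, and call the resulting arcs {\it legs}. The legs at $v$ form a star in $U_v$ with center in $U_v'$. A leg belonging to $e$ has its free end in $U_e$, and it misses $U_{e'}$ for all $e'\neq e$. Apply a compactly supported homeomorphism of $U_v'$ so that the points of $Z\cap\varphi^{-1}(v)$ lie on an initial subarc of one leg, this subarc being contained in $U_v'$.

Fix $e$, with $i,c,c'$ as before. Let $I_1<\dots<I_n$ be the selected intervals in $(c,c')$, and let $\alpha_1,\dots,\alpha_n\subset U_e$ be the segments given by Lemma \ref{lemm:crossing}. Let $J_0<\dots<J_n$ be the components of $(c+w/2,c'-w/2)\setminus\bigcup_k\Int I_k$. The set $U_e\cap\{\varphi_i\in J_k\}$ is connected, and $\varphi^1$ is constant on a connected open neighborhood of it in $U_e$. This set contains the end of $\alpha_k$ and the start of $\alpha_{k+1}$. For $k=0$ and $k=n$, the free ends of the two legs of $e$ take the place of the missing points. Join the two points by a broken geodesic in that neighborhood.

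The two legs, these broken geodesics and the $\alpha_k$ form a path along which $\varphi^1$ runs monotonically through $e$. Erase its loops to obtain $\gamma_e$. The initial subarcs of the legs in $U_v'$ and $U_{v'}'$ are retained, and distinct arcs $\gamma_e$ meet only at common endpoints. Thus \eqref{equ:graph} holds. Apart from what remains of the legs, each $\gamma_e$ is a broken geodesic on which $\varphi^1$ is piecewise affine in arclength.
\end{step}

\begin{step}[The values on the graph]
To {\it flatten} $u$ at a finite set $E$ means to compose it with a $1$-Lipschitz function $\R\to\R$ that is $\delta$-close to the identity and is constant near each point of $u(E)$. This increases neither $\Lip u$ nor $|\D u|$.

Subdivide the remaining parts of the legs at the points of $Z$, and flatten $u$ at all endpoints of the resulting arcs. Treat these arcs one at a time. Keep two short end pieces on which the flattened function is constant. Replace the middle piece by a broken geodesic in $U_v$ that misses all other arcs of $G$, and erase loops. Property \eqref{equ:graph} persists. Now $G$ consists of finitely many geodesic segments on which $\varphi^1$ is affine, and finitely many arcs on which both $\varphi^1$ and the flattened function are constant. Flatten again at the endpoints of all segments, and call the result $u^1$.

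Inside the interior of each segment $\alpha$ choose a closed subsegment $\alpha'$ whose interior contains the support of the derivative of $u^1|_\alpha$. Mollify $u^1$ along each $\alpha$ at scale $1/k$, and let $h_k\colon G\to\R$ be the resulting change. For large $k$, the function $h_k$ is supported in the interiors of the $\alpha'$ and is $(2\Lip u)$-Lipschitz on each $\alpha$. Moreover, $h_k\to0$ uniformly and $\alpha'$ has positive distance from $G\setminus\alpha$. Hence $h_k$ is $(2\Lip u)$-Lipschitz on all of $G$ for large $k$. Extend $h_k$ to $X$ with the same constant and bounds. By Lemma \ref{lemm:calculus}(c), adding a suitable convex combination of the $h_k$ to $u^1$ gives a function $u^2$ with
\begin{equation}\label{equ:u2}
|u^2-u|\leq3\delta,\qquad\Lip u^2\leq3\Lip u,\qquad\|\D u^2\|_{L^2}\leq\|\D u\|_{L^2}+\delta.
\end{equation}
On each $\alpha'$, the function $u^2$ is smooth in arclength and constant near the ends. It is locally constant on the rest of $G$.

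Define $s\colon G\to\Sigma$ so that it maps each $\gamma_e$ monotonically onto $e$ in the same direction as $\varphi^1$, is affine and non-constant on every $\alpha'$, and is locally constant elsewhere. This map is Lipschitz. Extend it to a Lipschitz map $X\to\R^N$, and set
$$\varphi^2=(1-\tau)\varphi^1+\tau s.$$
Here $\tau\in(0,1)$ is so small that $\varphi^2-\varphi^1$ has supremum and Lipschitz constant at most $\delta$. Then $\varphi^2$ maps $\gamma_e$ monotonically onto $e$, and it is affine and injective on each $\alpha'$. Consequently
$$u^2=\psi_0\circ\varphi^2\quad\text{on }G,$$
where $\psi_0$ is a function on the $1$-skeleton that is smooth on every edge and constant near every vertex.
\end{step}

\begin{step}[The faces]
Let $T$ be a face. By \eqref{equ:graph}, the four arcs corresponding to its sides form a Jordan curve in the open disk $\varphi^{-1}(V_T)$. This curve bounds a closed disk $\Delta_T$ there. If $e\not\subset\partial T$, then $\varphi(\gamma_e)$ comes within $w$ of the midpoint of $e$, so $\gamma_e$ leaves $\varphi^{-1}(V_T)$. As the interior of $\gamma_e$ misses $\partial\Delta_T$, the arc $\gamma_e$ misses $\Int\Delta_T$. Thus the sets $\Int\Delta_T$ are distinct components of $X\setminus G$. Each $\gamma_e$ borders two of them. The union of the $\Delta_T$ is therefore open and closed away from the vertices, and so it equals $X$.

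Identify the plane of $T$ with $\R^2$, with the origin at the center of $T$, and let $\Pi$ be the orthogonal projection of $\R^N$ onto it. There is a $(1+\delta)$-bi-Lipschitz diffeomorphism $\Theta$ of $\R^2$ taking $T$ to a rounded polygon. One may take $\Theta(z)=z-\beta\chi(z)|z|^2z$, where $\chi$ is a cutoff function equal to $1$ near $T$ and $\beta>0$ is small. A side at distance $a$ from the origin then acquires curvature $2\beta a+O(\beta^2)$.

Apply Lemma \ref{lemm:replacement} to $(\Theta\circ\Pi\circ\varphi^2,u^2)$ and $\Delta_T$, and call the result $(P_T,v_T)$. The function $\psi_0\circ\Theta^{-1}$ on $\partial\Theta(T)$ extends smoothly to the plane. By Lemma \ref{lemm:graph}, $P_T\colon\Delta_T\to\Theta(T)$ is monotone, and $v_T$ is a Lipschitz function of $P_T$ on $\Delta_T$. Define
$$f^\delta=(\varphi^\delta,u^\delta)=(\Theta^{-1}\circ P_T,v_T)\quad\text{on }\Delta_T.$$
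These definitions agree with $f^2=(\varphi^2,u^2)$ on $G$. Hence $\varphi^\delta\colon X\to\Sigma$ is monotone, and $u^\delta=\Psi^\delta\circ\varphi^\delta$, where $\Psi^\delta$ extends $\psi_0$ and is Lipschitz on each face. Since $\Sigma$ is a finite polyhedron, $\Psi^\delta$ is Lipschitz. By \eqref{equ:class} and Lemma \ref{lemm:calculus}(a),(b),
$$\Lip f^\delta\leq(1+\delta)^2\Lip f^2,\qquad|\D f^\delta|\leq(1+\delta)^2|\D f^2|.$$

Let $f=(\varphi,u)$ and $\delta\to0$. From \eqref{equ:phi1}, \eqref{equ:u2} and $m(O)<\delta$ we get
$$\limsup\Lip f^\delta\leq L+3\Lip u,\qquad\limsup\|\D f^\delta\|_{L^2}\leq\|\D f\|_{L^2}.$$
On the $\delta$-dense set $Z\subset G$ we have $f^\delta-f=f^2-f=O(\delta)$. Together with the Lipschitz bound, this shows that $f^\delta\to f$ uniformly. Now Lemma \ref{lemm:calculus}(c) gives \eqref{equ:goal}.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
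The space $(\Lip(X),\|\cdot\|)$ embeds isometrically in $C(X)\times L^q(\nu;\mathsf H)$, so it is separable. Let $(u_n)$ be a dense sequence in which every term occurs infinitely often. Start with the map $\varphi^{(0)}$ of Lemma \ref{lemm:start}. Proposition \ref{prop:step} gives, successively, monotone maps $\varphi^{(n)}$ and smooth functions $\psi_n$ with
$$\|\varphi^{(n)}-\varphi^{(n-1)}\|<\varepsilon_n,\quad\|u_n-\psi_n\circ\varphi^{(n)}\|<\varepsilon_n,\quad\Lip\varphi^{(n)}\leq\Lip\varphi^{(n-1)}+\varepsilon_n.$$
We take $\varepsilon_1=1$ and choose $\varepsilon_{n+1}\leq\varepsilon_n/2$ once $\psi_n$ is known. By the chain rule, it can be chosen so that
$$\|f-\varphi^{(n)}\|\leq2\varepsilon_{n+1}\quad\text{implies}\quad\|\psi_n\circ f-\psi_n\circ\varphi^{(n)}\|<\varepsilon_n.$$

The maps $\varphi^{(n)}$ converge uniformly to a Lipschitz surjection $\varphi\colon X\to\Sigma$. By (D3), $\|\varphi-\varphi^{(n)}\|\leq2\varepsilon_{n+1}$, and hence $\|u_n-\psi_n\circ\varphi\|<2\varepsilon_n$. Thus the smooth functions of $\varphi$ are dense in $\Lip(X)$. In particular, every Lipschitz function is constant on the fibers of $\varphi$. So $\varphi$ is injective, and therefore a homeomorphism.

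Finally, compose $\varphi$ with a bi-Lipschitz map $\Sigma\to M$. The $\psi_n$ become Lipschitz functions on $M$. By mollification and Lemma \ref{lemm:calculus}(c), they can be replaced by smooth ones.
\end{proof}

\section{Sobolev spaces and modulus}\label{sec:sobolev}

Let $\mu$ be a finite Borel measure on $X$ and $1<p<\infty$. We apply Theorem \ref{thm:core} twice. The first application shows that upper gradients come from a derivation with values in $\R^2$. The second gives the coordinates.

A {\it plan} is a finite Borel measure $\eta$ on the constant speed curves $[0,1]\to X$ such that $\int\!\int_\gamma\rho\,ds\,d\eta(\gamma)\leq C\|\rho\|_{L^p(\mu)}$ for some $C$ and all Borel $\rho\geq0$. A plan vanishes on families of zero $p$-modulus. On pairs $(\gamma,t)$ put
$$d\nu=\ell(\gamma)\,d\eta\,dt,\qquad b(\gamma,t)=\gamma(t),\qquad\dot u(\gamma,t)=(u\circ\gamma)'(t)/\ell(\gamma).$$
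Then $u\mapsto\dot u$ is a derivation: (D3) holds along each curve, and hence for $\nu$ by dominated convergence. Let $(\nu_x)$ be the disintegration of $\nu$ over $b$. For every plan we have $|\dot u|\leq g_u\circ b$ almost everywhere. Eriksson-Bique and Soultanis \cite[Thm. 1.1]{ES} proved that for each $u\in N^{1,p}(X)$ there is a plan such that, on the set $\{g_u>0\}$, we have $\mu\ll b_\#\nu$ and $g_u(x)=\|\dot u\|_{L^\infty(\nu_x)}$ for $\mu$-almost every $x$.

\begin{prop}\label{prop:derivation}
There are a derivation $\D\colon\Lip(X)\to L^\infty(\mu;\R^2)$, with $b$ the identity of $X$, and a Borel family of norms $N_x$ on $\R^2$ with $|\cdot|\leq N_x\leq\sqrt2|\cdot|$, such that $g_u(x)=N_x(\D u(x))$ almost everywhere for every $u\in\Lip(X)$.
\end{prop}
\begin{proof}
Let $f\colon X\to\R^n$ be Lipschitz. For almost every $x$, the function $\xi\mapsto g_{\xi\cdot f}(x)$ on $\mathbb Q^n$ extends to a seminorm $|\cdot|_{f,x}$ on $\R^n$. Take the plans of \cite{ES} for the countably many functions $\xi\cdot f$ and add them with small positive weights. For the resulting plan and $\mu$-almost every $x$, either $|\cdot|_{f,x}$ vanishes or
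\begin{equation}\label{equ:plan}
|\xi|_{f,x}=\|\xi\cdot\dot f\|_{L^\infty(\nu_x)}\quad\text{for all }\xi\in\R^n.
\end{equation}
Moreover, $\mu\ll b_\#\nu$ on the set where $|\cdot|_{f,x}$ does not vanish.

Apply Theorem \ref{thm:core} to the derivation of this plan. Each $\dot f_i$ is a limit in $L^2(\nu)$ of derivatives of functions $\psi_k\circ\varphi$. Along a subsequence, the convergence holds in $L^2(\nu_x)$ for $b_\#\nu$-almost every $x$. By the chain rule, the derivative of $\psi_k\circ\varphi$, as an element of $L^2(\nu_x)$, depends linearly on the covector $d\psi_k(\varphi(x))$. So $\dot f_1,\dots,\dot f_n$ span a subspace of $L^2(\nu_x)$ of dimension at most two. By \eqref{equ:plan}, the kernel of $|\cdot|_{f,x}$ has codimension at most two almost everywhere.

The rest is the usual construction of charts, as in \cite{Che,ES}. Exhaust first the sets on which $|\cdot|_{f,x}$ is a norm for some $f$ with $n=2$, and then, in the remainder, those with $n=1$. On what is left take $n=0$. This partitions $X$ into countably many Borel sets $B$, each with a Lipschitz map $f\colon X\to\R^n$, $n\leq2$, such that the following holds. Almost everywhere on $B$, $|\cdot|_{f,x}$ is a norm, while for each $u\in\Lip(X)$ the seminorm $|\cdot|_{(f,u),x}$ is not.

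For almost every $x\in B$ there is thus a unique $a_u(x)\in\R^n$ with $|(-a_u(x),1)|_{(f,u),x}=0$. It follows that $g_u(x)=|a_u(x)|_{f,x}$. The map $u\mapsto a_u$ is linear. It satisfies the Leibniz rule, by \eqref{equ:plan} applied to $(f,u,v,uv)$. By John's theorem, choose injective linear maps $T_x\colon\R^n\to\R^2$, Borel in $x$, with $|T_xa|\leq|a|_{f,x}\leq\sqrt2|T_xa|$; for $n\leq1$ take them isometric. Put $\D u(x)=T_xa_u(x)$. Let $N_x=|T_x^{-1}\cdot|_{f,x}$ if $n=2$, and let $N_x$ be the Euclidean norm otherwise.

Only (D3) remains. Let $u_k\to0$ uniformly with bounded Lipschitz constants, and suppose that $\D u_k\to\omega$ weakly. By Mazur's lemma and boundedness, there are convex combinations $v_k$ of the tails with $\D v_k\to\omega$ in $L^p$. Then $(v_k)$ is a Cauchy sequence in the Banach space $N^{1,p}(X)$, and its limit is zero. Hence $\omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
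Assume first that $M$ is closed. Apply Theorem \ref{thm:core}, with $q=\max\{p,2\}$, to the derivation of Proposition \ref{prop:derivation}. By Lemma \ref{lemm:calculus}(a),(b), there is a bounded Borel family of linear maps $L_x\colon T^*_{\varphi(x)}M\to\R^2$ with $\D(\psi\circ\varphi)(x)=L_x(d\psi)$ almost everywhere, for every smooth $\psi$. Define $H=N_x\circ L_x$ on $T^*_{\varphi(x)}M$. Then (i) holds.

For Lipschitz $u$, statement (ii) is contained in Theorem \ref{thm:core}. Let $u\in N^{1,p}(X)$ be arbitrary. By the theorem of Ambrosio, Gigli and Savar\'e \cite{AGS}, there are Lipschitz functions $u_k\to u$ in $L^p$ with $(g_{u_k})$ bounded in $L^p$. Mazur's lemma, applied to a weakly convergent subsequence of $(\D u_k)$, gives convex combinations that are Cauchy in $N^{1,p}(X)$. They converge to $u$, and (ii) follows.

For (iii), take a countable $C^1$-dense set of smooth functions $\psi$. By (i), $p$-almost every curve $\gamma$, parametrized by arclength, satisfies $|d\psi((\varphi\circ\gamma)')|\leq H(d\psi)$ for all these $\psi$ at almost every time. Hence
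\begin{equation}\label{equ:one}
ds_H\leq ds\quad\text{along $p$-almost every curve},
\end{equation}
where we identify $X$ with $M$ by $\varphi$. This gives $\Mod_p\Gamma\leq\Mod_p(\Gamma;H,\mu)$.

Conversely, let $u=d(x_0,\cdot)$, with $x_0$ in a countable dense set. By (i) and (ii) there are smooth $\psi_k\to u$ uniformly such that $\rho_k=(H(d\psi_k)-1)^+$ tends to zero in $L^p(\mu)$. Pass to a subsequence with $\sum_k\rho_k\in L^p(\mu)$. The curves with $\int_\gamma\sum_k\rho_k\,ds_H=\infty$ have zero modulus for $(H,\mu)$. On any subcurve $\gamma'$, from $x$ to $y$, of any other rectifiable curve of finite $H$-length,
$$|u(x)-u(y)|=\lim_k|\psi_k(x)-\psi_k(y)|\leq\lim_k\int_{\gamma'}(1+\rho_k)\,ds_H=\int_{\gamma'}ds_H.$$
Taking the supremum over $x_0$, we get $ds\leq ds_H$ outside a family of zero modulus for $(H,\mu)$. This gives $\Mod_p(\Gamma;H,\mu)\leq\Mod_p\Gamma$. In particular the two moduli have the same null families. Combined with \eqref{equ:one}, this proves the statement about lengths.

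Now let $M=\R^2$. Write $X$ as the union of a closed disk $A_0$ and consecutive closed annuli $A_1,A_2,\dots$. By compactness, for $n\geq1$ there is $l_n>0$ such that any two points of $A_n$ are joined by a curve of length at most $l_n$ in $A_{n-1}\cup A_n\cup A_{n+1}$. Choose a continuous weight $\omega>0$ with $\omega\leq2^{-n}/l_n$ on this union and with $\int\omega^p\,d\mu<\infty$. In the length metric given by $\omega\,ds$, the diameter of $\bigcup_{k\geq n}A_k$ tends to zero. The completion is therefore a geodesic sphere $\hat X=X\cup\{\infty\}$.

Apply the closed case to $\hat X$ with the measure $\omega^p\mu$, obtaining $\varphi$ and $\hat H$. Identify the complement of $\varphi(\infty)$ with $\R^2$, and put $H=(\omega\circ\varphi^{-1})\hat H$. The change of metric and measure divides upper gradients by $\omega$ and preserves $p$-modulus. This gives (i) and (iii). For (ii), multiply the approximating functions by a fixed smooth cutoff function.
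\end{proof}

\section{Reciprocal lower bound and other applications}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Condition \eqref{equ:pointwise} does not depend on the choice of Riemannian metric, so it may be checked in coordinates with Lebesgue measure.

Assume \eqref{equ:lower}. Fix linearly independent rational covectors $\xi,\eta$. The parallelogram
$$P_r=\{z':|\xi\cdot(z'-z)|\leq r/2,\ |\eta\cdot(z'-z)|\leq r/2\}$$
has area $r^2/|\xi\wedge\eta|$. Let $Q_r=\varphi^{-1}(P_r)$. By Theorem \ref{thm:main}(iii),
$$\Mod_2\Gamma_1(Q_r)\cdot\Mod_2\Gamma_2(Q_r)\leq\frac1{r^4}\int_{P_r}H(\xi)^2\,d\varphi_\#\mu\int_{P_r}H(\eta)^2\,d\varphi_\#\mu.$$
For Lebesgue almost every $z$, the right side tends to $\theta(z)^2H(\xi)^2H(\eta)^2/|\xi\wedge\eta|^2$ as $r\to0$. This proves \eqref{equ:pointwise} for rational covectors, and by continuity for all.

Conversely, assume \eqref{equ:pointwise}. Fix a quadrilateral $Q$ and $\varepsilon>0$. In a compact metric measure space, the modulus of the curves joining two disjoint closed sets equals their capacity computed with Lipschitz functions \cite[Thm. 1.1]{EP2}. So for $i=1,2$ there is a Lipschitz function $u_i$ on $Q$, equal to $0$ and $1$ on the two sides joined by $\Gamma_i(Q)$, with
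$$\int_{\Int Q}g_{u_i}^2\,d\mu\leq\Mod_2\Gamma_i(Q)+\varepsilon.$$
Extend $u_i$ to a compactly supported Lipschitz function on $X$, and approximate it by $\psi_i\circ\varphi$ as in Theorem \ref{thm:main}(ii). Put $V=\varphi(\Int Q)$. If the approximation is close enough, a degree argument shows that $(\psi_1,\psi_2)(V)$ contains $(\varepsilon,1-\varepsilon)^2$. By the area formula, \eqref{equ:pointwise} and the Cauchy--Schwarz inequality,
\begin{align*}
(1-2\varepsilon)^2&\leq\int_V|d\psi_1\wedge d\psi_2|\,dA\leq\sqrt\kappa\int_VH(d\psi_1)H(d\psi_2)\,d\varphi_\#\mu\\
&\leq\sqrt\kappa\,(\Mod_2\Gamma_1(Q)+2\varepsilon)^{1/2}(\Mod_2\Gamma_2(Q)+2\varepsilon)^{1/2}.
\end{align*}
Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PI}]
A PI space is bi-Lipschitz equivalent to a length space and supports a $p$-Poincar\'e inequality for some $p>1$. For this $p$, the pointwise Lipschitz constant of a Lipschitz function $v$ is at most $Cg_v$ almost everywhere; see \cite{Che,HKST}. The assertion is local, so we may use the notation from the proof of Theorem \ref{thm:main} and work in a coordinate patch of $M$.

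By Theorem \ref{thm:core}, $\D u(x)$ lies in the range of $L_x$ for almost every $x$, say $\D u(x)=L_xa$. For almost every $x$ and all rational $\xi$, the pointwise Lipschitz constant of $u-\xi\cdot\varphi$ at $x$ is then at most $CN_x(L_x(a-\xi))$. Let $\xi\to a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
We first give $K$ an intrinsic metric, following \cite{Sto,HKT}. Let $(u_j)$ be a sequence that is dense both in $\mathcal F$ and in $C(K)$. Choose $c_j>0$ so that $m=\sum_jc_j\mu_{\langle u_j,u_j\rangle}$ is finite. Put
$$\mathcal L=\{u\in\mathcal F:\mu_{\langle u,u\rangle}\leq m\},\qquad d(x,y)=\sup_{u\in\mathcal L}|u(x)-u(y)|.$$
The family $\mathcal L$ is equicontinuous and contains the functions $\sqrt{c_j}\,u_j$. Since $K$ is a continuum, $d$ is a metric inducing its topology, and each $u_j$ is Lipschitz.

The family $\mathcal L$ is closed under change of sign, addition of constants, maxima, minima and uniform limits. It therefore contains the functions $d(x,\cdot)$, and then all $1$-Lipschitz functions. By strong locality it contains all locally $1$-Lipschitz functions. In particular it contains the distance from a point measured along $\varepsilon$-chains. This distance must therefore equal $d$ for every $\varepsilon>0$, and so $(K,d)$ is geodesic.

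By a theorem of Bing \cite{Bin}, a compatible geodesic metric on a subcontinuum of a compact geodesic space extends to a compatible geodesic metric on the whole space. We use it to extend $d$ to the sphere $X=\R^2\cup\{\infty\}$.

All energy measures are absolutely continuous with respect to $m$. Pointwise Gram--Schmidt orthogonalization of the $u_j$ gives a linear map $\D\colon\mathcal F\to L^2(m;\ell^2)$ with $\langle\D u,\D v\rangle\,m=\mu_{\langle u,v\rangle}$. Applied to the restrictions to $K$ of functions in $\Lip(X)$, this is a derivation. Indeed, (D1) was shown above, and (D2) is the Leibniz rule for energy measures. Property (D3) holds because a uniformly convergent sequence of bounded energy converges weakly in $\mathcal F$.

Let $\varphi$ be given by Theorem \ref{thm:core} with $q=2$, and identify the complement of $\varphi(\infty)$ with $\R^2$. The smooth functions of $\varphi$ approximate each $u_j$ uniformly and in energy, so they form a core. The formula for $\mathcal E$ is the chain rule.
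\end{proof}

\end{document}
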